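\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\ls}{\lesssim}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bP}{\mathbf P}
\newcommand{\bI}{\mathbf I}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Screened VPL system uniformly in the collision frequency]{The screened Vlasov-Poisson-Landau system in the whole space with polynomial perturbation, uniformly in the collision frequency}
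\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Vlasov-Poisson-Landau system in $\R^3$ with a screened self-consistent field and Coulomb collisions of frequency $\nu\in[0,1]$. We prove global existence, uniqueness, Landau damping and Taylor dispersion for perturbations that are small in a polynomially weighted Sobolev space, with a smallness condition independent of $\nu$. The Sobolev threshold $\nu^{1/3}$ of periodic plasmas is therefore absent. The background may be a Maxwellian, or any sufficiently regular homogeneous solution that remains Penrose stable, however far from equilibrium. The proof combines commuting vector fields with a form of the semigroup method whose extra dissipation survives the limit $\nu\to0$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Models and equations}
We consider a distribution $F(t,x,v)\ge0$, with $x,v\in\R^3$, which solves the screened Vlasov-Poisson-Landau (VPL) system
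\begin{equation}\label{vpl}
\pa_tF+v\cdot\na_xF+E\cdot\na_vF=\nu Q(F,F),\qquad E=-\na_xW*_x\Big(\int_{\R^3}F\,dv-1\Big).
\end{equation}
Here $\nu\in[0,1]$, and $Q$ is the Landau operator with Coulomb potential:
\begin{gather*}
Q(g,h)=\na_v\cdot\big(a[g]\na_vh-b[g]h\big)=a[g]:\na_v^2h+8\pi gh,\\
a[g]=\frac{|v|^2\mathrm{Id}-v\otimes v}{|v|^3}*g,\qquad b[g]=-\frac{2v}{|v|^3}*g .
\end{gather*}
The main example is $\widehat W(k)=(1+|k|^2)^{-1}$, which describes ions screened by thermalized electrons.

If $G(s,v)$ solves the homogeneous equation $\pa_sG=Q(G,G)$ with $G(0)=G_0$, then $G(\nu t,v)$ solves \eqref{vpl}. We study its stability under the following assumptions, where $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.
\begin{itemize}
\item[$\mathbf{(A1).}$] $\widehat W$ is real and even, and $|\widehat W(k)|\ls\langle k\rangle^{-2}$.
\item[$\mathbf{(A2).}$] $G_0\ge0$ has the mass, momentum and energy of $\mu$, and $\jv^{N_0}G_0\in H^{N_0}$ for a large integer $N_0$.
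\item[$\mathbf{(A3).}$] There is $\kappa>0$ such that for all $s\ge0$, $k\ne0$ and $\re z\ge0$,
\[
\Big|1+\widehat W(k)\int_0^\infty e^{-z\tau}\,\tau\,\widehat G\Big(s,\frac{\tau k}{|k|}\Big)d\tau\Big|\ge\kappa .
\]
\end{itemize}

\begin{rmk}
(A3) is the Penrose condition along the trajectory. By Lemma \ref{penrose}, it holds if $G_0=\mu$ and $\inf\widehat W>-1$. It also holds if $\widehat W\ge0$ and $G_0$ is positive and radial, for instance a kappa distribution of large index. For $W=0$ it holds for every $G_0$.
\end{rmk}

\subsection{Reformulation}
Write $F=G+f$ with $G=G(\nu t,v)$. Set $\rho[g]=\int g\,dv$, $E[g]=-\na_xW*\rho[g]$, $\rho=\rho[f]$ and $E=E[f]$. Then \eqref{vpl} becomes
\begin{equation}\label{eq}
\cL f=\cN:=-E\cdot\na_vf+\nu Q(f,f),\qquad f(0)=f_0,
\end{equation}
where
\begin{equation}\label{split}
\begin{gathered}
\cL g=\cA g-\nu\cB g+E[g]\cdot\na_vG,\\
\cA g=\pa_tg+v\cdot\na_xg-\nu Q(G,g)+\nu M\chi g,\qquad \cB g=M\chi g+Q(g,G).
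\end{gathered}
\end{equation}
The function $\chi(v)\ge0$ is smooth, compactly supported and equal to $1$ for $|v|\le M$. The constant $M$ is fixed in Lemma \ref{lower}. We denote by
\[
\bP g=\big(\rho[g]+u\cdot v+\theta(|v|^2-3)\big)\mu,\qquad u=\int vg\,dv,\quad\theta=\frac16\int(|v|^2-3)g\,dv,
\]
the projection onto the kernel of $Lg=Q(\mu,g)+Q(g,\mu)$. It satisfies $\bP L=L\bP=0$.

\subsection{Notations}
The Fourier variables of $x$ and $v$ are $k$ and $\eta$. Implicit constants never depend on $\nu$ or on the final time. We write $|g|_p=|g|_{L^2_p}=|\jv^pg|_{L^2_v}$ and $|g|_{H^m_p}=|\jv^pg|_{H^m_v}$. The dissipation norm is
\[
|g|_{D,p}^2=\int\big(|\na_v(\jv^pg)|_\sigma^2+\jv^{2p-3}|g|^2\big)dv,\qquad|\xi|_\sigma^2=\jv^{-3}\big(|\xi|^2+|v\times\xi|^2\big),
\]
so that $|g|_{H^1_{p-3/2}}\ls|g|_{D,p}\ls|g|_{H^1_p}$. Double bars denote the $L^2_x$ norms of these quantities. According to the context, $(\cdot,\cdot)_p$ is the inner product of $|\cdot|_p$ or of $\|\cdot\|_p$. We abbreviate $L^q_tL^2_xL^2_p$ to $L^qL^2_p$.

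Let $Y=\na_v+t\na_x$ and $Z=(\na_x,Y)$. These vector fields commute with $\pa_t+v\cdot\na_x$, $\rho[\cdot]$ and $E[\cdot]$, and obey the Leibniz rule on $Q$. For $g(t,x,v)$ and $e(t,x)$ we set
\[
\|g\|_{m,p}=\sum_{|\al|\le m}\|Z^\al g\|_p,\qquad\|e\|_{(m)}=\sum_{|\al|\le m}\|Z^\al e\|_{L^2_x}\sim\big\|(1+\jt|k|)^m\hat e\big\|_{L^2_k}.
\]
The extra dissipation is
\[
\cO(g)=\int|k|\,|\hat g(k,\cdot)|^2_{H^{-1}_2}\,dk .
\]
It controls $\||\na_x|^{1/2}\rho[g]\|^2_{L^2_x}$, because $\jv^{-2}\in H^1$. On a finite interval $[t_0,T]$ we define
\begin{gather*}
\|g\|_{V_p}^2=\sup_t\|g\|_p^2+\nu\int\|g\|_{D,p}^2dt,\qquad\|g\|^2_{X_p}=\|g\|_{V_p}^2+\int\cO(g)\,dt,\\
\|R\|_{X_p^*}=\sup_{\|\varphi\|_{X_p}\le1}\int|(R,\varphi)_p|\,dt .
\end{gather*}
Thus $\|R\|_{X_p^*}\le\|R\|_{L^1L^2_p}$ and $\|\nu R\|_{X_p^*}\le\nu^{1/2}\|R\|_{L^2L^2_{p+2}}$. Also $\|R\|_{X_{p'}^*}\ls\|R\|_{X_p^*}$ for $p'\le p$.

We fix integers $n\ge10$ and $\ell\ge27$. The weight index $p$ ranges over the integers in $[7,\ell]$.

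\subsection{Main results}
The decay is measured by the two lengths
\[
\lambda(t)=1+\frac{t}{\sqrt{1+\nu t}},\qquad d(t)=1+\frac{\sqrt{\nu t^3}}{1+\nu t}.
\]

\begin{thm}[Stability and decay, uniformly in $\nu$]\label{main}
Assume (A1)--(A3) with $N_0=N_0(n,\ell)$ large enough. There are $\ve_0,C>0$, independent of $\nu\in[0,1]$, such that the following holds. If $G_0+f_0\ge0$ and
\[
\|\jv^\ell f_0\|_{H^n(\R^3\times\R^3)}\le\ve\le\ve_0,
\]
then \eqref{eq} has a unique global solution $f\in L^\infty_{loc}H^2_xL^2_7\cap L^2_{loc}H^2_xH^1_7$, and $G+f\ge0$. It satisfies
\begin{equation}\label{m1}
\|f(t)\|_{n-2,\ell}\le C\ve\qquad\text{for }\nu t\le1 .
\end{equation}
For all $t\ge0$ and $0\le j\le4$, we have Landau damping,
\begin{equation}\label{m2}
\|\na_x^j\rho(t)\|_{L^2_x}\le C\ve\lambda(t)^{-j},\qquad\|E(t)\|_{L^\infty_x}\le C\ve\lambda(t)^{-5/2},
\end{equation}
and Taylor dispersion,
\begin{equation}\label{m3}
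\|\na_x^jf(t)\|_{11}\le C\ve\,d(t)^{-j}.
\end{equation}
\end{thm}

\begin{cor}\label{cor}
(1) Let $E^\nu$ be the field of the solution with datum $f_0$ and collision frequency $\nu$. Then $\sup_{t\ge0}\jt\|E^\nu(t)-E^0(t)\|_{L^\infty_x}\to0$ as $\nu\to0$.

(2) If $n\ge17$ and also $\sum_{|\al|\le5}\|\pa_{x,v}^\al f_0\|_{L^1_xL^2_\ell}\le\ve$, then for $\nu t\le1$,
\[
|\hat\rho(t,k)|\ls\ve(1+\jt|k|)^{-5},\qquad\|\rho(t)\|_{L^\infty_x}\ls\ve\jt^{-3},\qquad\|E(t)\|_{L^\infty_x}\ls\ve\jt^{-4}.
\]
\end{cor}

\begin{rmk}
(1) For $\nu t\le1$, the rates in \eqref{m2} are those of free transport with square integrable data. For $\nu t\ge1$ they are those of a heat equation with diffusivity $1/\nu$. Estimate \eqref{m3} shows that $\na_xf$ itself decays from the time $\nu^{-1/3}$ on.

(2) Theorem \ref{main} requires no weight in $x$ and no Gaussian decay in $v$. It does not require $G_0$ to be close to $\mu$. The indices $n,\ell,N_0$ are not optimized.

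(3) Boundedness of $\widehat W$ at $k=0$ is essential to the proof. We make no claim about the unscreened field.
\end{rmk}

\subsection{Strategies and ideas of the proof}
We first place the theorem among earlier results and then describe the method.

At fixed $\nu>0$, Guo proved stability of the Maxwellian for the Landau equation and the VPL system on the torus \cite{G1,G2}. Strain and Zhu treated the VPL system in $\R^3$ \cite{SZ}. Perturbations with polynomial tails were reached by the semigroup method of Gualdani, Mischler and Mouhot \cite{GMM}. It was adapted to Coulomb collisions by Carrapatoso and Mischler \cite{CM}, and to self-consistent fields by Cao, Deng and Li \cite{CDL}. For the cutoff Boltzmann equation, stability of large homogeneous solutions goes back to \cite{AEP}. The neighbourhoods obtained in these works are not uniform as $\nu\to0$.

At $\nu=0$, Mouhot and Villani proved Landau damping on the torus for analytic and Gevrey data \cite{MV}. Plasma echoes obstruct its extension to Sobolev spaces \cite{B2}. In $\R^3$ with a screened field, dispersion weakens the echoes, and Bedrossian, Masmoudi and Mouhot obtained damping in finite regularity \cite{BMM}; see also \cite{HNR,HNX}. For the unscreened problem we refer to \cite{IPWW}.

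The transition between the two regimes has mainly been studied on the torus. Sobolev perturbations of size $\ve\nu^{1/3}$ are stable, by Bedrossian \cite{B1} for Fokker-Planck collisions and by Chaturvedi, Luk and Nguyen \cite{CLN} for Landau collisions. Zhao and Zi \cite{ZZ} recently found norm inflation for data exceeding this size by a logarithmic factor. Bedrossian, Zhao and Zi \cite{BZZ} allow a size independent of $\nu$ in Gevrey classes. They also extend \cite{CLN} to homogeneous backgrounds near the Maxwellian.

In the whole space, Bedrossian, Coti Zelati and Dolce \cite{BCD} proved uniform stability of the Maxwellian, with phase mixing and Taylor dispersion, for the non-cutoff Boltzmann equation without a field. These results leave open whether the finite-regularity theorem of \cite{BMM} persists under collisions, in a neighbourhood independent of $\nu$. Theorem \ref{main} shows that it does. To our knowledge this was not known even for $G=\mu$.

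Our starting point is the strategy of \cite{CDL}. In a polynomially weighted space the energy estimate closes only up to terms of low weight. Those terms are recovered from the dissipation of a functional $\int_0^\infty\|S(\tau)f\|^2d\tau$, where $S$ is the linear semigroup. The semigroup is controlled by two Duhamel formulas, one for the bounded part of the collisions and one for the field.

That dissipation degenerates with $\nu$. We therefore generate ours from free transport, observed in a negative norm:
\begin{equation}\label{J}
J(g)=\int_0^\infty\cO\big(e^{-\tau v\cdot\na_x}g\big)\,d\tau .
\end{equation}
The boundedness of $J$ is a smoothing estimate in the sense of Kato \cite{Ka}. The term $\cB$ is then a perturbation when $|k|\gg\nu$. The Duhamel formula for the field becomes a Volterra equation, which (A3) allows us to invert.

\subsubsection{Comments on the vector fields}
We commute with $Z$, as in \cite{Sm,CLN}. The echo term $Z^\al E\cdot\na_vf$ is bounded by $\ve\jt^{-1/2}\|Z^\al E\|_{L^2_x}$, and the extra dissipation puts $Z^\al E$ in $L^2_{t,x}$. This misses integrability by a logarithm. As in \cite{BMM}, we let the highest norms grow, and the loss disappears at lower order.

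\subsubsection{Difference between short and long times}
After the time $1/\nu$ the frequencies $|k|\ls\nu$ behave like a viscous fluid, and $Y$ is no longer useful. By then, each $\na_x$ has gained a factor $\nu$. We rescale to $\nu=1$ and use a macroscopic estimate. The splitting of the semigroup is arranged so that its polynomial part carries no mass, momentum or energy. This replaces the Poincar\'e inequality used in \cite{CDL}.

\subsection{Organization of the paper}
Section \ref{sec2} treats the background, the collision operator and local existence. Section \ref{sec3} contains the linear theory, the nonlinear estimates and the proofs of the main results.

\section{Basic estimates}\label{sec2}

\subsection{Preliminaries on the homogeneous Landau equation}
We use three known results on $\pa_sG=Q(G,G)$.
\begin{itemize}
\item Bounded solutions of finite energy are unique \cite{F}.
\item If $G_0\ge0$ is bounded by a Maxwellian, the solution is global and Schwartz for $s>0$, and its Fisher information does not increase \cite[Theorem 1.2]{GS}. The initial Fisher information is $\ls|G_0|_{H^2_2}$ \cite[Section 2]{GS}.
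\item Suppose a normalized datum has finite entropy and a finite moment of order $q>19/2$. Then this moment grows at most linearly. The entropy relative to $\mu$ is $O((1+s)^{-\beta})$ for $0<\beta<\frac{2q^2-25q+57}{9(q-2)}$. The constants depend on the datum only through these two quantities; see \cite[Theorem 2]{CDH} and the moment estimates proved there.
\end{itemize}

\begin{lem}\label{hom}
Let $r=n+2\ell+6$. If (A2) holds with $N_0$ large enough, then $G$ is global and
\begin{equation}\label{G}
|G(s)-\mu|_{H^r_r}\ls(1+s)^{-1},\qquad a[G(s)]\xi\cdot\xi\gtrsim|\xi|_\sigma^2 .
\end{equation}
\end{lem}

\begin{proof}
By approximation it suffices to treat normalized $G_0\in C_c^\infty$, with constants depending only on $|G_0|_{H^{N_0}_{N_0}}$. The Fisher information and Sobolev's inequality give $|G|_{L^3}\ls1$. The Csisz\'ar-Kullback-Pinsker and Cauchy-Schwarz inequalities give $\int\jv^{q/2}|G-\mu|\ls(1+s)^{1/2-\beta/4}$. So, for large $N_0$, any prescribed moment of $|G-\mu|$ decays at any prescribed algebraic rate.

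At least half of the mass lies in $|v_*|\le3$, and
\[
a[G]\xi\cdot\xi\gtrsim\jv^{-3}\int_{|v_*|\le3}|(v-v_*)\times\xi|^2G(v_*)\,dv_* .
\]
Let $|\xi|=1$. Then $|(v-v_*)\times\xi|$ is the distance from $v_*$ to a line. Thin tubes carry little mass by the $L^3$ bound, so the integral is $\gtrsim1$. It is also $\gtrsim|v\times\xi|^2$ when $|v\times\xi|\ge6$. This proves the second bound.

Next we show $|G|_{H^j}\ls1$ by induction on $0\le j\le r+1$. Put $D_j=1+|G|_{H^{j+1}_{-3/2}}$. We sum the Gagliardo-Nirenberg inequality between $H^{j+1}$ and $L^1$ over unit cubes and use the moments. This gives $\vartheta<1$ with
\[
|\jv^{3/2}\na^iG|_{L^q}\ls D_j^\vartheta\qquad(i\le j,\ 2\le q\le3).
\]
Apply $\pa^\beta$, $|\beta|\le j$, to the equation. Apart from $a[G]\na\pa^\beta G$, the flux is bounded by products $(|\cdot|^{-2}*|\na^{i_1}G|)\,|\na^{i_2}G|$ with $i_1+i_2\le j$. We estimate the first factor by the Hardy-Littlewood-Sobolev inequality.

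If $i_1<j$, the first factor is bounded in $L^6$ by induction, and we put the second in $L^3$. If $i_1=j$, the first is $\ls|\na^jG|_{L^{12/5}}$ in $L^{12}$, while $|\jv^{3/2}G|_{L^{12/5}}\ls1$. In both cases the product is $\ls D_j^\vartheta$ in $L^2_{3/2}$. Hence $\frac d{ds}|G|^2_{H^j}+cD_j^2\le C$. Since $|G|_{H^j}\ls D_j$, the induction closes. Interpolation with the decaying moments gives the first bound in \eqref{G}.
\end{proof}

Letting $s\to\infty$ shows that (A3) also holds with $\mu$ in place of $G$. For $\mu$ and real $z$, the expression in (A3) is real. It tends to $1$ as $z\to\infty$ and equals $1+\widehat W$ at $z=0$. Therefore
\begin{equation}\label{jeans}
1+\widehat W(k)\ge\kappa .
\end{equation}

\begin{lem}\label{penrose}
Assume (A1) and (A2). Then (A3) holds if $G_0$ is positive and radial and $\widehat W\ge0$. It also holds if $G_0=\mu$ and $\inf\widehat W>-1$.
\end{lem}

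\begin{proof}
The solution stays radial by uniqueness, and positive by the maximum principle. The derivative of its one-dimensional marginal is $-2\pi yG(s,|y|)$. So for $\re z>0$ the integral in (A3) equals
\[
I(s,z)=2\pi\int_\R\frac{y^2G(s,|y|)}{z^2+y^2}\,dy,
\]
and $\operatorname{Im}I(s,i\omega)=-2\pi^2\omega G(s,|\omega|)$ on the imaginary axis. Thus $I$ is real only for real $z$. It is positive there, and at most $1$ if $G=\mu$.

It follows that $1+wI\ne0$ for every $w$ in the closure of the range of $\widehat W$. By \eqref{G}, $I$ is continuous for $s\in[0,\infty]$ and $\re z\ge0$, and tends to $0$ uniformly as $|z|\to\infty$. Compactness gives $\kappa$.
\end{proof}

\subsection{Upper and lower bound for the Landau operator}
The next two lemmas are variants of estimates in \cite{CM,CDL}.

\begin{lem}\label{upper}
We have
\begin{equation}\label{Q}
|(Q(g,h),\varphi)_p|\ls\big(|g|_7|h|_{D,p}+|\rho[g]|\,|h|_p\big)|\varphi|_{D,p}.
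\end{equation}
Moreover, $|\cB g|_{2\ell}+|Q(g,\pa_v^\beta G)|_{2\ell}\ls|g|_7$ for $|\beta|\le n$.
\end{lem}

\begin{proof}
With $z=v-v_*$ we have
\[
\frac{|z\times\xi|^2}{|z|^3}\ls\Big(1+\frac1{|z|}\Big)\langle v_*\rangle^5|\xi|_\sigma^2,\qquad
\Big|\frac z{|z|^3}-\frac v{\jv^3}\Big|\ls\Big(1+\frac1{|z|^2}\Big)\frac{\langle v_*\rangle^3}{\jv^3}.
\]
For the first bound, separate $|z|\le1$ from $|z|\ge1$. For the second, use the mean value theorem when $|v|\ge2\langle v_*\rangle$ and the triangle inequality otherwise. Consequently,
\begin{equation}\label{ab}
|a[g]\xi\cdot\xi'|\ls|g|_7|\xi|_\sigma|\xi'|_\sigma,\qquad\big|\jv^3b[g]+2v\rho[g]\big|\ls|g|_7+|\cdot|^{-2}*(\jv^3|g|).
\end{equation}
The last convolution is $\ls|g|_7$ in $L^6$. Put $\tilde h=\jv^ph$, $\tilde\varphi=\jv^p\varphi$ and $\mathbf q=pv\jv^{-2}$, so that $|\mathbf q|_\sigma\ls\jv^{-5/2}$. Then
\begin{equation}\label{ibp}
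(Q(g,h),\varphi)_p=-\int\big(a[g](\na\tilde h-\mathbf q\tilde h)-b[g]\tilde h\big)\cdot(\na\tilde\varphi+\mathbf q\tilde\varphi)\,dv .
\end{equation}
Now \eqref{Q} follows from \eqref{ab} and $|\jv^{-3/2}\tilde h|_{L^2\cap L^3}\ls|h|_{D,p}$. The last assertion follows from the nondivergence form of $Q$ and \eqref{G}.
\end{proof}

\begin{lem}\label{lower}
For $M$ large, $(Q(G,g)-M\chi g,g)_p\le-c|g|^2_{D,p}$, and the same holds with $\mu$ in place of $G$. Consequently,
\begin{equation}\label{energy}
\|g\|_{V_p}^2\ls\|g(t_0)\|_p^2+\int|(\cA g,g)_p|\,dt .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{ibp} and $\na\cdot b[G]=-8\pi G$,
\[
(Q(G,g),g)_p=-\int a[G]\na\tilde g\cdot\na\tilde g+\int\big(a[G]\mathbf q\cdot\mathbf q+b[G]\cdot\mathbf q+4\pi G\big)\tilde g^2 .
\]
By \eqref{ab}, the bracket equals $-2p\jv^{-3}+O(\jv^{-4})$. It is therefore at most $M\chi-\jv^{-3}$ for large $M$. We conclude by \eqref{G}.
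\end{proof}

\subsection{Weighted estimates}

\begin{lem}
For vector fields $e(x)$ and $\psi(v)$ we have
\begin{gather}
|(e\cdot\na_vg,g)_p|\ls\|e\|_{L^\infty_x}\|g\|_p^2,\label{anti}\\
|(E[g]\cdot\psi,\varphi)_p|\ls|\psi|_{H^1_{2\ell}}\,\cO(g)^{1/2}\cO(\varphi)^{1/2},\label{dual}\\
\|g(t)\|_{L^\infty_xL^2_p}\ls\jt^{-3/2}\|g(t)\|_{2,p}.\label{KS}
\end{gather}
If $\nu T\le s_0$ and $(m_1,m_2)$ is $(2,0)$ or $(0,2)$, then
\begin{equation}\label{tri}
\nu\int_0^T|(Q(g,h),\varphi)_p|\,dt\le C_{s_0}\|\langle\na_x\rangle^{m_1}g\|_{V_7}\|\langle\na_x\rangle^{m_2}h\|_{V_p}\|\varphi\|_{V_p}.
\end{equation}
\end{lem}

\begin{proof}
Integration by parts gives \eqref{anti}. Plancherel's theorem and the boundedness of $\widehat W$ give \eqref{dual}. The embedding $H^2_x\subset L^\infty_x$ gives \eqref{KS} for $t\le1$ and, with \eqref{Q}, gives \eqref{tri}. For $t\ge1$ let $\tilde g(y,v)=\jv^pg(y+tv,v)$. Then
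\[
\int|\tilde g(x-tv,v)|^2dv\le t^{-3}\int\sup_w|\tilde g(y,w)|^2dy\ls t^{-3}\|\tilde g\|^2_{L^2_yH^2_v}\ls t^{-3}\|g\|_{2,p}^2 .\qedhere
\]
\end{proof}

\begin{thm}[Local existence]\label{local}
There is $\ve_*>0$, independent of $\nu$, such that \eqref{eq} has a local solution starting from $f(t_0)$ in each of the following cases.
\begin{itemize}
\item[(a)] $\|f(t_0)\|_{n-2,\ell}\le\ve_*$ and $\|f(t_0)\|_{n,\ell}<\infty$. Then $Z^\al f\in V_\ell$ for $|\al|\le n$.
\item[(b)] $\nu>0$ and $\sum_{j\le4}\|\na_x^jf(t_0)\|_{\ell-2j}\le\ve_*$. Then $\na_x^jf\in V_{\ell-2j}$ for $j\le4$.
\end{itemize}
For fixed $\nu$ and bounded $t_0$, the time of existence is bounded below. Nonnegativity of $G+f$ is preserved, and the solution is unique in the class of Theorem \ref{main}.
\end{thm}

\begin{proof}
We use the usual iteration. Given $f$, let $F'=G+f'$ solve
\[
\pa_tF'+v\cdot\na_xF'+E[f]\cdot\na_vF'=\nu Q(G+f,F')
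\]
with the prescribed datum. For small $f$, \eqref{G} and \eqref{ab} make $a[G+f]$ positive definite. So this is a linear Fokker-Planck equation, or a transport equation if $\nu=0$, and it preserves nonnegativity.

Differentiate it and apply \eqref{Q}, \eqref{energy} and \eqref{anti}, placing in $L^\infty_x$ a factor that has two derivatives to spare. The highest terms of $\nu Q(f,f')$ are absorbed by the dissipation. In the commutators with $E[f]\cdot\na_v$, we write $\na_v=Y-t\na_x$ in case (a). In case (b) we use the dissipation of the lower derivative, whose weight is larger by two. On a short interval, Gronwall's lemma then bounds all iterates by a fixed multiple of the datum. In case (a), the estimate of order $n$ is linear in the norms of order $n$.

The difference $h'=f_1'-f_2'$, with $h=f_1-f_2$, solves
\[
(\pa_t+v\cdot\na_x+E[f_1]\cdot\na_v)h'-\nu Q(G+f_1,h')=-E[h]\cdot\na_vF_2'+\nu Q(h,F_2').
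\]
The same estimates give
\[
\frac d{dt}\|h'\|_7^2\ls\|h'\|_7^2+\big(1+\|f_2'\|^2_{H^2_xH^1_7}\big)\|h\|_7^2 .
\]
This yields convergence of the iteration and uniqueness.
\end{proof}

The energy identities below, and the continuity in time of the norms, are justified in these classes by mollification and truncation in $v$.

\section{Global regularity}\label{sec3}

\subsection{Extra dissipation from the semigroup method}
Throughout this subsection $p\ge9$, and from (A1) we use only that $\widehat W$ is bounded. All the operators are diagonal in $k$, and the estimates also hold for each fixed $k$. By truncating large $|k|$, we may assume that the norms to be absorbed are finite.

\begin{lem}\label{passive}
On any interval $[t_0,T]$ we have $\|g\|_{X_p}\ls\|g(t_0)\|_p+\|\cA g\|_{X_p^*}$.
\end{lem}

\begin{proof}
Let $h=\jv^2g$. Up to a constant factor, the functional \eqref{J} equals $(\mathfrak mh,h)_0$, where $\mathfrak m$ is the Fourier multiplier
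\[
\mathfrak m(k,\eta)=\int_0^\infty|k|\langle\eta-\tau k\rangle^{-2}d\tau\in[0,\pi],\qquad k\cdot\na_\eta\mathfrak m=|k|\langle\eta\rangle^{-2}.
\]
Therefore
\[
\frac d{dt}(\mathfrak mh,h)_0+c\,\cO(g)=2\big(\jv^2(\cA g+\nu Q(G,g)-\nu M\chi g),\mathfrak mh\big)_0 .
\]
The coefficients $a[G]$ and $b[G]$ are bounded, and $\mathfrak m$ is bounded on every $H^m_v$. So the terms with a factor $\nu$ are $\ls\nu\|h\|^2_{L^2_xH^1_v}\ls\nu\|g\|^2_{D,p}$.

The remaining term is $2(\cA g,\varphi)_p$ with $\varphi=\jv^{2-2p}\mathfrak mh$. The same property of $\mathfrak m$ gives $\|\varphi\|_{X_p}\ls\|g\|_{X_p}$. Hence
\[
\int\cO(g)\,dt\ls\|g\|_{V_p}^2+\|\cA g\|_{X_p^*}\|g\|_{X_p},
\]
and \eqref{energy} concludes the proof.
\end{proof}

We now restore the field and the operator $\cB$.

\begin{lem}\label{high}
There is $C_0\ge1$ such that, if $\hat g$ is supported in $|k|>C_0\nu$, then on any interval $[t_0,T]$,
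\begin{equation}\label{lin}
\|g\|_{X_p}\ls\|g(t_0)\|_p+\|\cL g\|_{X_p^*}.
\end{equation}
\end{lem}

\begin{proof}
Let $g_1$ solve $\cA g_1=\cL g+\nu\cB g$ with $g_1(t_0)=g(t_0)$. We claim that, for $C_0$ large and each $|k|>C_0\nu$,
\begin{equation}\label{claim}
\|\widehat{\rho[g]}(\cdot,k)\|_{L^2_t}\le2\kappa^{-1}\|\widehat{\rho[g_1]}(\cdot,k)\|_{L^2_t}.
\end{equation}
Call these two functions $y$ and $y_1$, and put $w=\widehat W(k)$. Taking $|k|t$ as the time variable, we may assume in Steps 1 and 2 that $|k|=1$ and $\nu\le1/C_0$.

\smallskip\noindent{\bf Step 1. The kernel.}
Let $\gamma(t)$, $t\ge t'$, solve $\cA\gamma=0$ at frequency $k$, with $\gamma(t')=k\cdot\na_vG(\nu t')$. By Duhamel's formula,
\[
y(t)+\int_{t_0}^tK(t,t')y(t')\,dt'=y_1(t),\qquad K(t,t')=-iw\int\gamma(t)\,dv .
\]
Put $\tau=t-t'$ and $Y'=\na_v+i\tau k$. The commutators of $\cA$ with powers of $Y'$ consist of $\nu Q(\pa^\beta G,\cdot)$ and $\nu M\pa^\beta\chi$, $\beta\ne0$, acting on lower powers. Since $\rho[\pa^\beta G]=0$, induction with \eqref{Q} and \eqref{energy} gives $|(Y')^\beta\gamma(t)|_p\ls1$ for $|\beta|\le2$.

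Thus $|K|\ls\langle\tau\rangle^{-2}$ and $|\gamma|_{H^2_p}\ls\langle\tau\rangle^2$. The equation then gives $|\pa_t(e^{i\tau k\cdot v}\gamma)|_p\ls\nu\langle\tau\rangle^2$. Hence
\[
\big|K(t,t')-w\tau\widehat G(\nu t',\tau k)\big|\ls\min\{\langle\tau\rangle^{-2},\nu\langle\tau\rangle^3\}\le\nu^{1/10}\langle\tau\rangle^{-3/2}.
\]

\smallskip\noindent{\bf Step 2. Freezing the background.}
Let $T_0=C_0^{1/2}$. Choose $\zeta\in C_c^\infty(-1,1)$ such that the functions $\zeta_j(t)=\zeta(t/T_0-j)$ satisfy $\sum_{j\ge0}\zeta_j^2=1$ on $[0,\infty)$. With $K_j(\tau)=w\tau\widehat G(\nu jT_0,\tau k)$ we have
\[
\zeta_jy+K_j*(\zeta_jy)=\zeta_jy_1+\int_{t_0}^te_j(t,t')y(t')\,dt',
\]
where
\[
e_j=\zeta_j(t')\big(K_j(\tau)-K(t,t')\big)+\big(\zeta_j(t')-\zeta_j(t)\big)K(t,t').
\]
Since $\pa_sG$ is bounded in $W^{3,1}$, Step 1 gives
\[
\Big(\sum_j|e_j|^2\Big)^{1/2}\ls\big(\nu^{1/10}+\nu T_0+T_0^{-1/2}\big)\langle\tau\rangle^{-3/2}\ls C_0^{-1/10}\langle\tau\rangle^{-3/2}.
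\]
By (A3) and the Paley-Wiener theorem, the causal operator $1+K_j*$ has an inverse of norm at most $1/\kappa$ on $L^2(t_0,T)$. Summing the squares over $j$ and using Young's inequality, we obtain
\[
\kappa\|y\|_{L^2}\le\|y_1\|_{L^2}+CC_0^{-1/10}\|y\|_{L^2}.
\]
This proves \eqref{claim}.

\smallskip\noindent{\bf Step 3. Conclusion.}
The proof of \eqref{dual} and the bound \eqref{claim} give
\[
\|E[g]\cdot\na_vG\|_{X_p^*}\ls\||\na_x|^{1/2}\rho[g]\|_{L^2_{t,x}}\ls\|g_1\|_{X_p}.
\]
Applying Lemma \ref{passive} to $g_1$ and to $g$, we find, with a constant independent of $C_0$,
\[
\|g\|_{X_p}\ls\|g(t_0)\|_p+\|\cL g\|_{X^*_p}+\nu^{1/2}\|g\|_{L^2L^2_7}.
\]
The embedding $H^1_{p-3/2}\subset L^2_7$ is compact, so $|g|_7\le\delta|g|_{D,p}+C_\delta|g|_{H^{-1}_2}$ for each $\delta>0$. The last term is thus $\ls(\delta+C_\delta C_0^{-1/2})\|g\|_{X_p}$. We absorb it by choosing first $\delta$ and then $C_0$.
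\end{proof}

\begin{cor}
Let $\cL g=R$ on $[0,T]$, with $\nu T\le s_0$, and let $m\le n$. With constants depending on $s_0$,
\begin{align}
\sum_{|\al|\le m}\|Z^\al g\|_{X_\ell}&\ls\|g(0)\|_{m,\ell}+\sum_{|\al|\le m}\|Z^\al R\|_{X_\ell^*},\label{I}\\
\sum_{|\al|\le m}\|Z^\al g\|^2_{V_\ell}&\ls\|g(0)\|^2_{m,\ell}+\Big(\int\|E[g]\|_{(m)}dt\Big)^2+\sum_{|\al|\le m}\int|(Z^\al R,Z^\al g)_\ell|\,dt.\label{II}
\end{align}
\end{cor}

\begin{proof}
On the frequencies $|k|\le C_0\nu$ we have $\|(\cL-\cA)g\|_\ell\ls\nu\|g\|_\ell$. Lemma \ref{passive} and Gronwall's lemma therefore extend \eqref{lin} to all frequencies when $\nu T\le s_0$.

The commutator $[\cL,Z^\al]g$ is a linear combination of
\[
E[Z^{\al-\beta}g]\cdot\na_vZ^\beta G,\qquad\nu Q(Z^\beta G,Z^{\al-\beta}g),\qquad\nu Q(Z^{\al-\beta}g,Z^\beta G),\qquad\beta\ne0 .
\]
By \eqref{dual} and Lemma \ref{upper}, each is $\ls\|Z^{\al-\beta}g\|_{X_\ell}$ in $X_\ell^*$. Induction on $|\al|$ gives \eqref{I}.

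For \eqref{II}, use \eqref{energy} in the same induction. The field terms are bounded in $L^1L^2_\ell$, the collisional commutators involve only the norm $V_\ell$, and $\nu\cB$ is handled by Gronwall's lemma.
\end{proof}

\subsection{Macroscopic estimate}
In this subsection $\nu=1$ and $G=\mu$, and we write $\cL_\mu$ for $\cL$. Again, we use only (A3) and the boundedness of $\widehat W$. We separate the fluid part of $g$ by
\[
g^\flat=1_{|k|\le C_0}\bP g,\qquad g^\sharp=g-g^\flat,
\]
and define
\[
\|g\|_{U_p}=\|g^\sharp\|_{X_p}+\|g^\flat\|_{L^\infty L^2_0}+\|\na_xg^\flat\|_{L^2L^2_0}.
\]
All velocity norms of $g^\flat$ are equivalent. A source $R$ is measured by
\[
\cS_p(R,g)=\|R^\sharp\|_{X_9^*}^2+\|R^\flat\|^2_{L^1L^2_0+L^2L^2_0}+\int\big(\|R^\flat\|_0\|g^\flat\|_0+|(R^\sharp,g^\sharp)_p|\big)dt .
\]

\begin{lem}\label{macro}
If $p\ge9$ and $\cL_\mu g=R$ on $[t_0,T]$, then $\|g\|_{U_p}^2\ls\|g(t_0)\|_p^2+\cS_p(R,g)$.
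\end{lem}

\begin{proof}
We first prove the estimate of low weight
\begin{equation}\label{low}
\|g^\flat\|^2_{L^\infty L^2_0}+\|\na_xg^\flat\|^2_{L^2L^2_0}+\|g^\sharp\|^2_{L^2L^2_7}+\int\cO(g^\sharp)\,dt\ls\|g(t_0)\|_9^2+\cS_p(R,g).
\end{equation}
For $|k|>C_0$ it follows from Lemma \ref{high}. In Steps 1 and 2 we work at a frequency $|k|\le C_0$ and omit hats.

\smallskip\noindent{\bf Step 1. Splitting.}
Let $\cA g_1=R^\sharp$ with $g_1(t_0)=g(t_0)$. Lemma \ref{passive} bounds $\|g_1\|^2_{L^2L^2_7}$ by the right side of \eqref{low}. Put $h=g-(\bI-\bP)g_1$. Then $\bP h=\bP g$ and $h(t_0)=\bP g(t_0)$. Using $\bP L=L\bP=0$ and $\rho[(\bI-\bP)g_1]=0$, we compute
\[
\cL_\mu h=R^\flat+\Sigma,\qquad\Sigma=(\bI-\bP)\cB g_1+[ik\cdot v,\bP]g_1 .
\]
Let $|\cdot|_\mu$ be the norm of $L^2(\mu^{-1}dv)$, in which $\bP$ is orthogonal. Then
\[
|\jv\Sigma|_\mu\ls|g_1|_7,\qquad|\bP\Sigma|_\mu\ls|k||g_1|_7 .
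\]
By uniqueness for the linear equation, $h$ takes its values in $L^2(\mu^{-1})$.

\smallskip\noindent{\bf Step 2. The Gaussian part.}
Write $h^\perp=(\bI-\bP)h$ and $|h^\perp|_*=|\jv^{-1/2}h^\perp|_\mu$. The operator $L$ is symmetric in $L^2(\mu^{-1})$, and $-(Lh,h)_\mu\gtrsim|h^\perp|_*^2$ by \cite{G1}. Let $\varrho,u,\theta$ be the coefficients of $\bP h$. By \eqref{jeans},
\[
\mathcal E=|h|_\mu^2+\widehat W|\varrho|^2\sim|h|_\mu^2 .
\]
The field cancels in the derivative of $\mathcal E$, which leaves
\[
\frac{d\mathcal E}{dt}+c|h^\perp|_*^2\ls|g_1|_7\big(|h^\perp|_*+|k||\bP h|_\mu\big)+|R^\flat|_\mu|\bP h|_\mu .
\]

To recover $\bP h$ we use a compensating functional, as in \cite{Kw}. Let $\mathsf Ch=(\bI-\bP)(k\cdot v\,\bP h)$. Explicitly,
\[
\mathsf Ch=\Big((k\cdot v)(u\cdot v)-\frac{|v|^2}3k\cdot u+\theta\,k\cdot v\,(|v|^2-5)\Big)\mu,\qquad|\mathsf Ch|_\mu\sim|k|(|u|+|\theta|).
\]
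Up to the contributions of $R^\flat+\Sigma$, we have
\begin{gather*}
\pa_th^\perp=-i\mathsf Ch-(\bI-\bP)(ik\cdot v\,h^\perp)+Lh^\perp,\qquad\pa_t\varrho=-ik\cdot u,\\
\pa_tu=-ik\big((1+\widehat W)\varrho+2\theta\big)+O(|k||h^\perp|_*),\qquad\pa_t\theta=-\tfrac i3k\cdot u+O(|k||h^\perp|_*).
\end{gather*}
Set $\mathcal I=\re(h^\perp,i\mathsf Ch)_\mu+\delta\re(i\varrho\,k\cdot\bar u)$. The first term produces $-|\mathsf Ch|^2_\mu$. The second produces
\[
\delta\big(-(1+\widehat W)|k|^2|\varrho|^2+|k\cdot u|^2-2|k|^2\re\varrho\bar\theta\big).
\]
All other terms contain $h^\perp$ or a source. For small $\delta$, \eqref{jeans} and Young's inequality give
\[
\frac{d\mathcal I}{dt}+c|k|^2|\bP h|_\mu^2\ls|h^\perp|_*^2+|g_1|_7^2+|R^\flat|_\mu\big(|\bP h|_\mu+|h^\perp|_*\big).
\]
For small $\delta'$ we thus have $\mathcal E+\delta'\mathcal I\sim|h|^2_\mu$ and
\[
\frac d{dt}(\mathcal E+\delta'\mathcal I)+c\big(|h^\perp|_*^2+|k|^2|\bP h|^2_\mu\big)\ls|g_1|_7^2+|R^\flat|_\mu\big(|\bP g|_\mu+|h^\perp|_*\big).
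\]
Integrate in $k$ and $t$. The left side controls $|h^\perp|_*$ in both $L^\infty_tL^2_k$ and $L^2_tL^2_k$, so the last product can be absorbed. Since $|g^\sharp|_7\ls|g_1|_7+|h^\perp|_*$, we obtain \eqref{low}.

\smallskip\noindent{\bf Step 3. The full weight.}
The function $g^\sharp$ solves
\[
\cA g^\sharp=R^\sharp+\cB g^\sharp-1_{|k|\le C_0}[ik\cdot v,\bP]g-1_{|k|>C_0}E[g]\cdot\na_v\mu .
\]
By Lemma \ref{upper} and \eqref{dual}, the inner products of the last three terms with $g^\sharp$ are
\[
\ls\|g^\sharp\|_7^2+\|\na_xg^\flat\|_0^2+\cO(g^\sharp).
\]
The lemma follows from \eqref{energy} and \eqref{low}.
\end{proof}

\subsection{Estimates on the energy}
In the next two lemmas $s_0\ge1$ is arbitrary. The constants and the smallness of $\ve$ may depend on it. If $\nu=0$, the condition $\nu t\le s_0$ allows all times.

\begin{lem}[Up to the collisional time]\label{stage1}
For small $\ve$, the solution exists as long as $\nu t\le s_0$. On every such interval $[0,t]$,
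\[
\sum_{|\al|\le n-2}\|Z^\al f\|_{X_\ell}\ls\ve .
\]
\end{lem}

\begin{proof}
With norms taken on $[0,t]$, define
\[
A_m(t)=\sum_{|\al|\le m}\|Z^\al f\|_{X_\ell},\qquad B_0(t)=\sum_{|\al|\le n}\|Z^\al f\|_{V_\ell},\qquad B_1(t)=\sum_{|\al|\le n-1}\|\na_xZ^\al f\|_{V_\ell}.
\]
We make the a priori assumption
\begin{equation}\label{boot}
A_{n-2}(t)+\jt^{-1/4}A_{n-1}(t)\le\ve_1,\qquad\text{where }\ve\le\ve_1\ll1 .
\end{equation}

\smallskip\noindent{\bf Step 1. Consequences of \eqref{boot}.}
We have $|\hat E|\ls|k||\hat\rho|$ and $\|\rho\|_{(m)}\ls\|f\|_{m,\ell}$. The Cauchy-Schwarz inequality in $k$ gives
\begin{equation}\label{Einf}
\|\na_x^jZ^\beta E\|_{L^\infty_x}\ls\ve_1\jt^{-5/2-j}\qquad(|\beta|+j\le n-5).
\end{equation}
We also have
\begin{equation}\label{E2}
\|E\|_{(n-2)}\ls\jt^{-1}\|\rho\|_{(n-1)}\ls\ve_1\jt^{-3/4}.
\end{equation}
From $\na_v=Y-t\na_x$ and \eqref{KS},
\begin{equation}\label{finf}
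\|\na_vZ^\beta f\|_{L^\infty_xL^2_\ell}\ls\ve_1\jt^{-1/2}\qquad(|\beta|\le n-5).
\end{equation}

Let $e(t)=\|E\|_{(n-1)}+\|\na_xE\|_{(n-1)}$, so that $\|E\|_{(n)}\ls\jt e$. By (A1), $|k|\langle k\rangle|\widehat W|\ls|k|^{1/2}$. Hence $\|e\|_{L^2(0,t)}\ls A_{n-1}(t)$. Applying Cauchy-Schwarz on dyadic intervals and summing, we get
\begin{equation}\label{dyadic}
\int_0^t\langle\tau\rangle^qe(\tau)\,d\tau\ls\ve_1\jt^{q+3/4}\qquad(q\ge-\tfrac12).
\end{equation}

Let $|\al|\le m\le n$, and consider $Z^\beta E\cdot\na_vZ^{\al-\beta}f$ with $\beta\ne0$. If $|\beta|\le n-5$ we use \eqref{Einf}. Otherwise $|\al-\beta|\le4$, and we use \eqref{finf}. This gives
\begin{equation}\label{comm}
\|[Z^\al,E\cdot\na_v]f\|_\ell\ls\ve_1\jt^{-3/2}\|f\|_{m,\ell}+\ve_1\jt^{-1/2}\|E\|_{(m)}.
\end{equation}
Each term of $Z^\al Q(f,f)$ has a factor with at most $n/2\le n-4$ derivatives. By \eqref{tri},
\begin{equation}\label{coll}
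\nu\int|(Z^\al Q(f,f),\varphi)_\ell|\,dt\ls\ve_1\sum_{|\beta|\le m}\|Z^\beta f\|_{V_\ell}\|\varphi\|_{V_\ell}.
\end{equation}

\smallskip\noindent{\bf Step 2. The highest derivatives.}
Apply \eqref{II} with $m=n$. By \eqref{dyadic}, $\int_0^t\|E\|_{(n)}\ls\ve_1\jt^{7/4}$. Then \eqref{anti}, \eqref{comm} and \eqref{coll} give $B_0^2\ls\ve_1^2\jt^{7/2}+\ve_1B_0^2$. Hence $B_0\ls\ve_1\jt^{7/4}$.

Next apply \eqref{II} to $\na_xf$, with $m=n-1$. Apart from $E\cdot\na_v\na_xZ^\al f$, the nonlinear field terms are
\[
Z^\beta E\cdot\na_v\na_xZ^{\al-\beta}f\quad(\beta\ne0),\qquad\na_xZ^\beta E\cdot\na_vZ^{\al-\beta}f .
\]
Use \eqref{Einf} if $|\beta|\le n-6$, and \eqref{finf} otherwise. The norms $\|\cdot\|_\ell$ of these terms are then
\[
\ls\ve_1\big(\jt^{-3/2}B_1+\jt^{-5/2}B_0+\jt^{-1/2}e\big).
\]
The proof of \eqref{coll} bounds the collision terms by $\ve_1(B_1+A_{n-1})B_1$. With \eqref{dyadic} we obtain $B_1\ls\ve_1\jt^{3/4}$. Consequently,
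\begin{equation}\label{top}
\|\na_vZ^\al f\|_\ell\ls B_0+tB_1\ls\ve_1\jt^{7/4}\qquad(|\al|\le n-1).
\end{equation}

\smallskip\noindent{\bf Step 3. Closing the assumption.}
For $|\al|\le n-1$, the bounds \eqref{Einf}, \eqref{comm} and \eqref{top} give
\[
\|Z^\al(E\cdot\na_vf)\|_\ell\ls\ve_1^2\jt^{-3/4}+\ve_1\jt^{-1/2}e .
\]
By \eqref{dyadic}, the integral of this over $[0,t]$ is $\ls\ve_1^2\jt^{1/4}$.

For $|\al|\le n-2$ we have $\|\na_vZ^\al f\|_\ell\ls\jt A_{n-1}\le\ve_1\jt^{5/4}$. Using \eqref{E2} in \eqref{comm}, we get the integrable bound
\[
\|Z^\al(E\cdot\na_vf)\|_\ell\ls\ve_1^2\jt^{-5/4}.
\]
Now \eqref{I} and \eqref{coll} yield
\[
A_{n-2}(t)+\jt^{-1/4}A_{n-1}(t)\le C_1\ve+C\ve_1^2,
\]
with $C_1\ge1$. For $\ve_1=2C_1\ve$ and small $\ve$, this improves \eqref{boot}. Continuity and Theorem \ref{local}(a) complete the proof.
\end{proof}

\begin{lem}[Taylor dispersion]\label{taylor}
For small $\ve$, $\nu t\le s_0$ and $j\le4$,
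\[
\|\na_x^jf(t)\|_{\ell-2j}\ls\ve(1+\nu t^3)^{-j/2}.
\]
\end{lem}

\begin{proof}
Put $\omega=(1+\nu t^3)^{1/2}\ls\jt$ and $\ell_j=\ell-2j$. Let $g_j=\omega^j\na_x^jf$ and $\Theta=\sum_{j\le4}\|g_j\|_{V_{\ell_j}}$. The case $j=0$ is known. For $j\ge1$ we apply \eqref{energy} to
\[
\cA g_j=\tfrac{3j}2\nu t^2\omega^{-2}g_j+\nu\cB g_j-E[g_j]\cdot\na_vG+\omega^j\na_x^j\cN .
\]

For the first term, separate $|\eta|\ge t|k|/2$ from $|\eta|\le t|k|/2$ to get
\[
t|k|(\omega|k|)^{j-1}\ls|\eta|(\omega|k|)^{j-1}+(|k|+|\eta+tk|)^j .
\]
Applied to the Fourier transform of $\jv^{\ell_j}f$, this gives
\[
t\omega^{-1}\|g_j\|_{\ell_j}\ls\|g_{j-1}\|_{D,\ell_{j-1}}+\|f\|_{j,\ell}.
\]
The first term thus contributes $\ls\|g_{j-1}\|^2_{V_{\ell_{j-1}}}+\ve^2$. The second is handled by Gronwall's lemma.

For the third term, write $t\na_x=Y-\na_v$ and integrate by parts. For $\psi=1$ or $\psi=\jv^{2\ell_j}\na_vG$, this gives
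\[
(\jt|k|)^j\Big|\int\hat f\psi\,dv\Big|\ls\sum_{|\al|\le j}|\widehat{Z^\al f}|_{H^{-1}_2}.
\]
Its contribution is therefore $\ls\sum_{|\al|\le j}\int\cO(Z^\al f)\,dt\ls\ve^2$.

The collision terms in $\omega^j\na_x^j\cN$ are $\nu Q(g_{j_1},g_{j_2})$ with $j_1+j_2=j$. We use \eqref{tri}, putting the two derivatives on the first factor if $j_1\le2$ and on the second otherwise. They contribute $\ls\Theta^3$. The term $E\cdot\na_vg_j$ contributes $\ls\ve\Theta^2$ by \eqref{anti}. For $j_1\ge1$, \eqref{Einf} gives
\[
\|\omega^{j_1}\na_x^{j_1}E\cdot\na_vg_{j_2}\|_{\ell_j}\ls\ve\omega\jt^{-7/2}\|\na_vg_{j_2}\|_{\ell_j}\ls
\begin{cases}\ve^2\jt^{-5/2},&\nu t^3\le1,\\ \ve\jt^{-2}\nu^{1/2}\|g_{j_2}\|_{D,\ell_{j_2}},&\nu t^3\ge1 .\end{cases}
\]
Its time integral is $\ls\ve^2+\ve\Theta$.

Induction on $j$ now gives $\Theta^2\ls\ve^2+\ve\Theta^2+\Theta^3$. By continuity, $\Theta\ls\ve$.
\end{proof}

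\begin{lem}[After the collisional time]\label{stage2}
There are $s_0\ge1$ and $c_0>0$, independent of $\nu\in(0,1]$, with the following property. If
\[
\ve':=\sum_{j\le4}\nu^{-j}\|\na_x^jf(s_0/\nu)\|_{\ell-2j}\le c_0,
\]
then the solution extends to all $t\ge s_0/\nu$, and $\|\na_x^jf(t)\|_{11}\ls\ve'(\nu/t)^{j/2}$ for $j\le4$.
\end{lem}

\begin{proof}
Take $\nu t$ and $\nu x$ as new variables, and call them $t,x$ again. The collision frequency becomes $1$, and $\widehat W(k)$ becomes $\widehat W(\nu k)$. So Lemma \ref{macro} applies with uniform constants. The datum at $t=s_0$ has size $\nu^{3/2}\ve'$. By (A1),
\begin{equation}\label{Escaled}
|\widehat{E[g]}|\ls\min\{|k|,\nu^{-1}\}\,|\widehat{\rho[g]}| .
\end{equation}

For $0\le i\le j\le4$, with norms taken on $[s_0,T]$, set
\[
g_{ij}=t^{i/2}\na_x^jf,\qquad\ell_{ij}=\ell-2i-2j\ge11,\qquad N_{ij}=\|g_{ij}\|_{U_{\ell_{ij}}},\qquad N=\sum N_{ij}.
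\]
These norms are finite for the solution of Theorem \ref{local}(b), by Lemma \ref{passive} with $p=9$. We assume a priori that $N\le\nu$. The implicit constants in Steps 1--3 do not depend on $s_0$.

Fix $g=g_{ij}$ and $p=\ell_{ij}$, and put $H=G-\mu$. Then $\cL_\mu g=R_1+R_2+R_3+R_4$, where
\begin{gather*}
R_1=\frac i{2t}g,\qquad R_2=Q(H,g)+Q(g,H)-E[g]\cdot\na_vH,\\
R_3=t^{i/2}\na_x^jQ(f,f),\qquad R_4=-t^{i/2}\na_x^j(E\cdot\na_vf).
\end{gather*}
We use two observations. First,
\[
\cS_p(R,g)\ls\|R\|\,(\|R\|+N)
\]
holds with $\|R\|=\|R\|_{L^1L^2_p}$, and also with $\|R\|=\|R\|_{X_p^*}$ when $R^\flat=0$. Second, since $|k|^{-1}$ is locally square integrable in $\R^3$,
\begin{equation}\label{flat}
\|h^\flat\|_{L^2_tL^\infty_xH^1_{\ell+2}}\ls\|\na_xh^\flat\|_{L^2L^2_0}.
\end{equation}

\smallskip\noindent{\bf Step 1. Linear terms.}
For $i\ge1$ we have $t^{-1/2}g_{ij}=g_{i-1,j}$ and $g_{i-1,j}^\flat=\na_xg^\flat_{i-1,j-1}$. Since $t\ge1$,
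\[
\cS_p(R_1,g)\ls\|g_{i-1,j}\|^2_{L^2L^2_p}\ls N_{i-1,j}^2+N_{i-1,j-1}^2 .
\]

By \eqref{G}, $|H|_{H^r_r}$ is $\ls s_0^{-1/2}$ in $L^2_t\cap L^\infty_t$. The sum $Q(H,g)+Q(g,H)$ is annihilated by $\bP$. By \eqref{Q} it is $\ls s_0^{-1/2}N$ in $X_p^*$; here the dissipation norm of $g^\sharp$ is taken in $L^2_t$ and that of $g^\flat$ in $L^\infty_t$.

The part $|k|>C_0$ of $E[g]\cdot\na_vH$ obeys the same bound, by \eqref{dual}. The part $|k|\le C_0$ is $\ls s_0^{-1/2}N$ in $L^1L^2_p$. Hence $\cS_p(R_2,g)\ls s_0^{-1/2}N^2$.

\smallskip\noindent{\bf Step 2. Nonlinear collisions.}
We have $\bP R_3=0$. Moreover, $R_3$ is a sum of terms $Q(h_1,h_2)$, where $h_m=g_{i_mj_m}$, $i_m\le j_m$, $i_1+i_2=i$ and $j_1+j_2=j$. By \eqref{Q}, we must bound $|h_1|_7|h_2|_{D,p}$ and $|h_1|_7|h_2|_p$ in $L^2_{t,x}$.

In the first product we put $h_2$ in $L^2_t$, and in the second we put $h_1$ in $L^2_t$. The other factor goes in $L^\infty_t$. The $\flat$ part of the factor in $L^2_t$ is controlled by \eqref{flat}. For its $\sharp$ part we use $H^2_x\subset L^\infty_x$, on $h_1$ if $j_1\le2$ and on $h_2$ if $j_1\ge3$. In the latter case $j_2+2<j$, so the weight $p+2$ is available. Thus $\|R_3\|_{X_p^*}\ls N^2$.

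\smallskip\noindent{\bf Step 3. Nonlinear field.}
Similarly, $R_4$ is a sum of terms $E[h_1]\cdot\na_vh_2$. By \eqref{Escaled}, $E[h_1]$ is $\ls\nu^{-1}N$ in $L^2_tL^2_x$, and also in $L^2_tH^2_x$ if $j_1\le2$.

If $j_1\ge1$, we use $|\na_vh_2|_p\ls|h_2|_{D,p+2}$ and argue as in Step 2, with both factors in $L^2_t$. The term is then $\ls\nu^{-1}N^2$ in $L^1L^2_p$. By \eqref{flat}, so is $E\cdot\na_vg^\flat$.

It remains to treat $R=E\cdot\na_vg^\sharp$. It is $\ls\nu^{-1}N^2$ in $L^1L^2_9$. This bounds every part of $\cS_p(R,g)$ except $\int|(R,g^\sharp)_p|\,dt$. For that integral we use \eqref{anti} and
\begin{equation}\label{agmon}
\|E\|_{L^\infty_x}\ls\big\||k|\hat\rho\big\|_{L^1_k}\ls\|\na_x^2\rho\|^{1/2}_{L^2_x}\|\na_x^3\rho\|_{L^2_x}^{1/2}.
\end{equation}
The right side is $\ls Nt^{-5/4}$, which is integrable. Altogether, $\cS_p(R_3+R_4,g)\ls\nu^{-1}N^3$.

\smallskip\noindent{\bf Step 4. Conclusion.}
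Lemma \ref{macro} and induction on $i$ give
\[
N^2\le Cs_0^4\nu^3\ve'^2+C\big(s_0^{-1/2}+\nu^{-1}N\big)N^2 .
\]
Fix $s_0$ with $Cs_0^{-1/2}\le1/4$. For small $c_0$, continuity gives $N\ls\nu^{3/2}\ve'$, which closes the assumption $N\le\nu$. Theorem \ref{local}(b) then extends the solution for all time. Undoing the scaling gives the stated decay.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Take $s_0$ from Lemma \ref{stage2}, and then choose $\ve_0$ small. Lemmas \ref{stage1} and \ref{taylor} give the solution for $\nu t\le s_0$, together with \eqref{m1}. In this range $\lambda\sim\jt$ and $d\sim(1+\nu t^3)^{1/2}$. So Lemma \ref{taylor} gives \eqref{m3}, and $\|\rho\|_{(4)}\ls\ve$ gives the first bound in \eqref{m2}. For $\nu=0$ this covers all times.

For $\nu>0$, Lemma \ref{taylor} at $t=s_0/\nu$ gives $\ve'\ls\ve$, so Lemma \ref{stage2} applies. Since $\lambda\sim d\sim(t/\nu)^{1/2}$ for $\nu t\ge s_0$, both bounds extend to all times.

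The bound on $E$ follows from \eqref{agmon}, which also holds in the original variables. Uniqueness and nonnegativity come from Theorem \ref{local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) On a fixed interval $[0,T]$, \eqref{m1} shows that $f^\nu$ solves the equation for $f^0$ up to an error $O_T(\nu)$ in $\|\cdot\|_7$. The difference estimate of Theorem \ref{local} gives $\|f^\nu-f^0\|_7=O_T(\nu)$. By interpolation with \eqref{m1}, $E^\nu\to E^0$ uniformly on $[0,T]\times\R^3$.

For $t\ge T$, \eqref{m2} gives $\jt\|E^\nu\|_{L^\infty_x}\ls\ve\langle T\rangle^{-1/4}$ for all $\nu\in[0,1]$. Let $\nu\to0$ and then $T\to\infty$.

(2) Let $\Lambda$ be the supremum of $(1+\jt|k|)^5|\hat\rho(t,k)|$ over all $k$ and $t\le T$, where $T$ is finite and $\nu T\le1$. Apply \eqref{I} at fixed $k$ with $m=5$. We bound the Fourier transform of each product in $\cN$ by the $L^2_x$ norms of its factors. Lemma \ref{stage1} and \eqref{Q} give
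\[
\Lambda\ls\ve+\ve\int_0^T\jt\|E\|_{(5)}\,dt\ls\ve+\ve\int_0^T\|\rho\|_{(6)}\,dt<\infty .
\]
Moreover, $\|\rho\|_{(3)}\ls\Lambda\jt^{-3/2}$. Since $n-2\ge15$,
\[
\|\rho\|_{(6)}\ls\|\rho\|_{(3)}^{3/4}\|\rho\|_{(15)}^{1/4}\ls\Lambda^{3/4}\ve^{1/4}\jt^{-9/8}.
\]
Hence $\Lambda\ls\ve+\ve^{5/4}\Lambda^{3/4}$, and so $\Lambda\ls\ve$. Integration in $k$ gives the remaining two bounds.
\end{proof}

\end{document}
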